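\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
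\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\hgt}{ht}

\title{Primes from binary cubic forms and missing digits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In every sufficiently large base there are infinitely many primes $p=x^3+2y^3$ such that $x$, $y$ and $p$ all omit a given digit. We prove this for every irreducible binary cubic form without a fixed prime divisor. In base $g$ we may omit an arbitrary set of $\eta g(\varphi(g)/g)^5$ digits, and the number of primes obtained is within a factor $1\pm\epsilon$ of the predicted one.

The proof combines Heath-Brown's treatment of bilinear forms with Weyl's inequality, Maynard's Fourier analysis of restricted digits, and a Brun--Hooley sieve on the digit positions.
\end{abstract}

\maketitle

\tableofcontents

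\section{Introduction}

A set of integers may be thin for an algebraic reason, as the values of a polynomial are, or for a combinatorial one, as the integers omitting a digit are. Primes have been found in a few sets of each kind. This paper imposes both kinds of restriction at once.

On the algebraic side there are two main lines of work. The first begins with the quadratic form $x^2+y^2$ and thins out one variable. Fouvry and Iwaniec \cite{FoI} took $y$ to be prime, and Friedlander and Iwaniec \cite{FI} took it to be a square. The second begins with Heath-Brown's theorem \cite{HB} on primes $x^3+2y^3$, which Heath-Brown and Moroz \cite{HBM} extended to all irreducible binary cubic forms. On the combinatorial side, Maynard \cite{May1} found primes omitting any one decimal digit. In a large base $g$ he could omit any $g^{23/80}$ digits, and many more if they form an initial or final interval (see also \cite{May2}).

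Pratt \cite{Pr} joined the first of these lines to Maynard's work, by counting primes $x^2+y^2$ in which $y$ omits three decimal digits. The quadratic problem has since advanced a good deal. Merikoski \cite{Mer} allows $y$ to run over an arbitrary set with $Y^{1-\delta}$ elements up to $Y$, and Green and Sawhney \cite{GS} find primes $x^2+4y^2$ with both variables prime.

Much less is known for cubic forms. The polynomial $x^3+2y^3$ has only about $Z^{2/3}$ values up to $Z$, and at this density the usual prime-detecting sieves have no room to spare. The estimate of Fouvry and Iwaniec that allows arbitrary weights on $y$ has no known cubic analogue. As far as we know, the only restriction that thins Heath-Brown's sequence by a power and is known to leave primes is a restriction on size: Li \cite{Li} takes $y$ near $x^{1-\delta}$ for any $\delta<5/67$.

We prove the cubic analogue of Pratt's theorem in large bases, with the digits of both variables and of the prime itself restricted.

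\begin{theorem}\label{thm:one}
Let $g$ be sufficiently large and let $a_0\in\{0,\ldots,g-1\}$. There are infinitely many primes $p=x^3+2y^3$, with $x,y$ positive integers, such that none of $x$, $y$, $p$ has the digit $a_0$ in base $g$.
\end{theorem}

The proof expands the digit conditions into phases $e(\theta_1x+\theta_2y+\theta_3(x^3+2y^3))$. The expansion costs a small power of the size of the variables, so we need Type I and Type II estimates that save a power unless the phase is close to a rational one. For the Type II sums we begin as Heath-Brown does: after Cauchy's inequality, one factor is recovered as the cross product of two copies of the other, divided by an integer $D$. The main new observation is that the phase is then a polynomial along progressions modulo $D$, and that its leading coefficient is in turn a polynomial in $D$. Applying Weyl's method in all three variables gives exactly the required rational approximation.

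The method handles general forms and many omitted digits. Let $f\in\Z[x,y]$ be a cubic form, irreducible over $\Q$, with no fixed prime divisor. Put
\begin{align*}
\sigma_p=\frac{\#\{v \bmod p: p\nmid f(v)\}}{p^2},\qquad \fS=\prod_p\frac{\sigma_p}{1-1/p}>0,
\end{align*}
where $v=(x,y)$. Given $\cB\subset\{0,\ldots,g-1\}$, let $\cA$ be the set of positive integers with no base $g$ digit in $\cB$, and let $\gamma=\log(g-|\cB|)/\log g$.

\begin{theorem}\label{thm:main}
Let $f$ be as above. Let $W\geq 0$ be smooth and not identically zero, with compact support in $\{v\in(0,1)^2:0<f(v)<1\}$. For every $\epsilon>0$ there is $\eta=\eta(f,W,\epsilon)>0$ with the following property. Suppose that
\begin{align}\label{eq:Bsize}
1\leq|\cB|\leq\eta g\Big(\frac{\varphi(g)}{g}\Big)^5.
\end{align}
Then for $X=g^n$, with $n$ sufficiently large, we have
\begin{align*}
\mathop{\sum\sum}_{\substack{x,y\in\cA\\ f(x,y)=p\in\cA}}W\Big(\frac xX,\frac yX\Big)\log p=(1+\theta)\,\fS\Big(\int W\Big)X^{5\gamma-3},\qquad|\theta|\leq\epsilon.
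\end{align*}
\end{theorem}

At least one of $f$ and $-f$ admits such a function $W$. The right side of \eqref{eq:Bsize} tends to infinity with $g$, so Theorem \ref{thm:one} follows. If $g$ is a prime, or a power of a fixed integer, we may omit a positive proportion of the digits in any pattern. This has a consequence in base ten.

\begin{corollary}\label{cor:decimal}
For every sufficiently long string of decimal digits there are infinitely many primes $p=x^3+2y^3$ such that the string occurs in none of $x$, $y$, $p$.
\end{corollary}

\begin{rmk}
The primes in Theorem \ref{thm:main} have size $X^3$, so they come from a sequence of exponential density $(5\gamma-3)/3<2/3$. For fixed $g$ and $\cB$ we do not show that $\theta\to0$, because two short ranges in the sieve are only bounded from above. We have not computed $\eta$, and the argument does not reach a single decimal digit. The lower bound required of $n$ is ineffective, since we use Siegel's theorem.
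\end{rmk}

We write $L=\log X$, $e(t)=e^{2\pi it}$, and $\|t\|$ for the distance from $t$ to $\Z$. For an integer vector $v$, we write $|v|$ for its supremum norm and $\gcd(v)$ for the greatest common divisor of its coordinates. The functions $\Lambda,\mu,\tau$ and the convolution $\star$ are used for ideals as well as for integers, and $q\mid g^\infty$ means that $q$ divides a power of $g$.

The letter $A$ denotes an arbitrarily large fixed number. The exponents $C$ and $c$ are positive, may change from line to line, and never depend on $g$ or $W$. In sections \ref{sec:outline} to \ref{sec:small} implied constants may depend on all the fixed data, including $g$, unless a subscript indicates otherwise.

\section{Initial reductions and outline}\label{sec:outline}

We deduce Theorem \ref{thm:main} from a statement in which digits do not appear. By a \emph{phase} we mean a real polynomial $P(v)$ of degree at most three with $P(0)=0$. Its \emph{height} $\hgt(P)$ is the least $Q\geq1$ for which there is a positive integer $q\leq Q$ such that
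\begin{align*}
\|q\theta\|\leq QX^{-j}\quad\text{whenever $\theta$ is the coefficient in $P$ of a monomial of degree $j$.}
\end{align*}
We define $\hgt_g(P)$ in the same way, but require $q\mid g^\infty$. Always $\hgt(P)\leq X^3$.

A function $w:\Z^2\to[0,\infty)$, depending on $X$, is \emph{$\delta$-admissible} if it is a finite sum $w(v)=\sum_Pc_Pe(P(v))$ over phases, where for all $Q\geq1$ and every $A$
\begin{align}
\sum_{\hgt(P)\leq Q}|c_P|&\ll Q^\delta,\label{eq:adm1}\\
\sum_{\hgt(P)\leq L^A,\ \hgt_g(P)>L^{A+1}}|c_P|&\ll L^{-A}.\label{eq:adm2}
\end{align}
In particular $w\ll X^{3\delta}$. Fix $g\geq2$ and $W$, and put
\begin{gather*}
F_0(v)=W(v/X)\one_{(f(v),g)=1},\qquad a(v)=w(v)F_0(v),\qquad\fS_g=\fS\prod_{p\mid g}\sigma_p^{-1},\\
\cX=\cX(w)=\sum_va(v),\qquad S(w)=\sum_{f(v)\text{ prime}}a(v)\log f(v).
\end{gather*}

\begin{proposition}\label{prop:main}
Let $0<\epsilon\leq1/100$. There is $\delta=\delta(f,\epsilon)\in(0,1/100]$ such that every $\delta$-admissible $w$ satisfies, for large $X$,
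\begin{align*}
S(w)=(1+O_f(\epsilon))\,\fS_g\cX(w)+O(X^2/L).
\end{align*}
\end{proposition}

We work in $K=\Q(\vartheta)$, where $f(\vartheta,1)=0$. Let $\fj$ be the fractional ideal generated by $1$ and $\vartheta$. For nonzero $v\in\Z^2$ the ideal $\fn(v)=(x-y\vartheta)\fj^{-1}$ is integral. Since $f$ is primitive, Gauss's lemma gives $\Nm\fn(v)=|f(v)|$. For an integral ideal $\fd$ put
\begin{align*}
\Gamma_\fd=\{v\in\Z^2:x-y\vartheta\in\fd\fj\},\qquad\rho(\fd)=[\Z^2:\Gamma_\fd]^{-1},\qquad\rho_g(\fd)=\rho(\fd)\one_{(\Nm\fd,g)=1}.
\end{align*}
The lattice $\Gamma_\fd$ contains $(\Nm\fd)\Z^2$ and has index at most $\Nm\fd$. The function $\rho$ is multiplicative on ideals of coprime norms, and $\rho(\fd)=1/p$ if $\Nm\fd=p$. Let $\lambda(\fd)$ be the length of a shortest nonzero vector of $\Gamma_\fd$. The pigeonhole principle gives $\lambda(\fd)\leq\rho(\fd)^{-1/2}\leq(\Nm\fd)^{1/2}$. As $f$ has at most three projective zeros modulo $p$, we also have $1-\sigma_p\leq\min(3/p,7/9)$.

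\begin{lemma}\label{lem:basic}
We have $\rho(\fd)\ll(\Nm\fd)^{-2/3}$. For fixed $k$ and $R\geq1$ we have, with $C=C(k)$,
\begin{align}
\sum_{\Nm\fd\leq R}\tau(\Nm\fd)^k\rho(\fd)&\ll(\log2R)^C,\label{eq:rhosum}\\
\sum_{0<|v|\leq R}\gcd(v)\,\tau(\fn(v))^k&\ll R^2(\log2R)^C,\label{eq:divsum}\\
\sum_{\Nm\fd\leq R^2}\lambda(\fd)^{-1}&\ll R^{1+o(1)}.\label{eq:lambdasum}
\end{align}
\end{lemma}

\begin{proof}
If $z$ is a shortest vector of $\Gamma_\fd$, then $\Nm\fd\leq|f(z)|\ll\rho(\fd)^{-3/2}$. This is the first claim, and \eqref{eq:rhosum} follows by comparison with an Euler product.

Landreau's inequality \cite{La} gives $\tau(m)^{3k}\ll\sum_{d\mid m,\,d\leq m^{1/12}}\tau(d)^C$. If $d\mid\Nm\fn$, then $\fn$ has a divisor $\fd$ with $d\mid\Nm\fd\mid d^3$. Since $\tau(\fn)\leq\tau(\Nm\fn)^3$, we obtain
\begin{align*}
\tau(\fn(v))^k\ll\sum_{\fd\mid\fn(v),\ \Nm\fd\ll R^{3/4}}\tau(\Nm\fd)^C.
\end{align*}
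Each of these lattices $\Gamma_\fd$ has $O(R^2\rho(\fd))$ points with $|v|\leq R$. This proves \eqref{eq:divsum} without the factor $\gcd(v)$. To insert that factor, write $v=dv'$ and sum over $d\leq R$. Finally, a given nonzero $z$ lies in $\tau(\fn(z))$ of the lattices, so the sum in \eqref{eq:lambdasum} is $\ll R^{o(1)}\sum_{0<|z|\leq R}|z|^{-1}$.
\end{proof}

There are $O(X^{3/2})$ prime power ideals whose norm is at most $X^3$ and not prime. Each equals $\fn(v)$ for $O(L^2)$ vectors $|v|\leq X$. Hence
\begin{align*}
S(w)=\sum_va(v)\Lambda(\fn(v))+O(X^2/L).
\end{align*}
A subscript such as $\leq U$ will restrict a function to ideals of norm at most $U$, and $\log$ will denote $\fn\mapsto\log\Nm\fn$. With $U=X^{1-3\epsilon}$ and $V=X^{1+\epsilon}$ we use Vaughan's identity
\begin{align*}
\Lambda=\Lambda_{\leq U}+\mu_{\leq V}\star\log-\Lambda_{\leq U}\star\mu_{\leq V}\star1+\Lambda_{>U}\star\mu_{>V}\star1.
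\end{align*}

The last term needs further decomposition. Fix a smooth nondecreasing function $G$, equal to $0$ on $(-\infty,6/5]$ and to $1$ on $[13/10,\infty)$. Write $G(\fd)$ for $G(L^{-1}\log\Nm\fd)$, and set $\nu=(\mu G)\star1$. Split $\nu=\nu_1+\nu_2+\nu_3+\nu_4$ by cutting the range of norms at
\begin{align*}
X^{3/2-\epsilon},\qquad X^{3/2+2\epsilon},\qquad X^{2-3\epsilon}.
\end{align*}
On ideals of norm $\asymp X^3$ we have $\Lambda_{>U}\star\nu_3=\nu_3\star\mu\star\log$. So on these ideals, with $Z=X^\epsilon$, we have $\Lambda=\Lambda_{\rm I}+\Lambda_{\rm II}+\Lambda_{\rm III}$, where
\begin{align*}
\Lambda_{\rm I}&=\mu_{\leq V}\star\log-\Lambda_{\leq U}\star\mu_{\leq V}\star1+\nu_3\star\mu_{\leq Z}\star\log,\\
\Lambda_{\rm II}&=(\Lambda_{>U}\star1)\star\big(\mu_{>V}(1-G)\big)+\Lambda_{>U}\star\nu_1+\nu_3\star(\mu_{>Z}\star\log),\\
\Lambda_{\rm III}&=\Lambda_{>U}\star(\nu_2+\nu_4).
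\end{align*}
Proposition \ref{prop:main} follows from the three estimates
\begin{align}
\sum_va(v)\Lambda_{\rm I}(\fn(v))&=(\fS_g+O(1/L))\cX+O(X^2/L),\label{eq:goalI}\\
\sum_va(v)\Lambda_{\rm II}(\fn(v))&=O(X^2/L),\label{eq:goalII}\\
\sum_va(v)|\Lambda_{\rm III}(\fn(v))|&=O_f(\epsilon\fS_g\cX)+O(X^2/L).\label{eq:goalIII}
\end{align}

Section \ref{sec:remainder} establishes level of distribution $X^{2-2\epsilon}$. We use it to prove \eqref{eq:goalI} in section \ref{sec:mainterm} and \eqref{eq:goalIII} in section \ref{sec:short}. Sections \ref{sec:first} to \ref{sec:small} prove \eqref{eq:goalII}. Digits first appear in section \ref{sec:digits}, where we bound the digit conditions above and below in terms of admissible weights. Section \ref{sec:end} finishes the proof.

\section{The remainder term in the sieve}\label{sec:remainder}

We need two standard facts about polynomials modulo one.

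\begin{lemma}\label{lem:weyl}
For each $k\geq1$ there is $C$ such that the following holds. Let $\Delta\geq2$, let $H\geq\Delta^C$ be an integer, and let $\psi(s)=\psi_ks^k+\cdots+\psi_0$ be a real polynomial.
\begin{itemize}
\item[(a)] If $|\sum_{1\leq s\leq H}e(\psi(s))|\geq H/\Delta$, then $\|q\psi_k\|\leq\Delta^CH^{-k}$ for some $1\leq q\leq\Delta^C$.
\item[(b)] Let $0<\kappa\leq\Delta^{-C}$. Suppose that for at least $H/\Delta$ integers $s\in[1,H]$ there is $1\leq q_s\leq\Delta$ with $\|q_s\psi(s)\|\leq\kappa$. Then $\|q\psi_k\|\leq\Delta^C\kappa H^{-k}$ for some $1\leq q\leq\Delta^C$.
\end{itemize}
\end{lemma}

\begin{proof}
See \cite[Lemmas 4.4 and 4.5]{GT}. In (b) one first fixes $q_s$ by the pigeonhole principle.
\end{proof}

We shall several times prove a bound $X^2L^C\hgt(P)^{-c}$ for a sum that is trivially $\ll X^2L^C$, always in the following way. We assume that the sum is at least $X^2/\Delta$, where $\Delta\geq L$, and show that $\hgt(P)\leq\Delta^C$. Since $\hgt(P)\leq X^3$, we may suppose that $\Delta\leq X^{c'}$, with $c'$ small in terms of $f$ and $\epsilon$. We write
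\begin{align*}
Y_1\lesssim Y_2\quad\text{if}\quad Y_1\leq\Delta^CY_2\quad\text{with }C=C(f,\epsilon).
\end{align*}
As $X$ is large, this notation absorbs all constants, including those depending on $g$ and $W$.

Call a function $F$ on $\Q^2$ \emph{tame}, with period $q\lesssim1$, if it is supported on the integer points of the support of $W(v/X)$, if $|F|\lesssim1$, and if
\begin{align}\label{eq:tame}
|F(v+qu)-F(v)|\lesssim|u|/X\qquad(v\in\Q^2,\ u\in\Z^2).
\end{align}
The function $F_0$, extended by zero, is tame with period $g$. A phase of height $\lesssim1$ is the sum of a rational polynomial with denominator $\lesssim1$ and a polynomial whose coefficients in degree $j$ are $\lesssim X^{-j}$. So if $F$ is tame and $\hgt(P)\lesssim1$, then $Fe(P)$ is tame.

This allows a downward induction on the degree. Suppose that a sum formed with $Fe(P)$ is at least $X^2/\Delta$, where $F$ is tame and $\deg P\leq j$. Let $P_j$ be the homogeneous part of degree $j$. It is enough to prove that
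\begin{align}\label{eq:target}
\text{for each }z\in\{(1,0),\ldots,(1,3)\}\text{ there is }1\leq q'\lesssim1\text{ with }\|q'P_j(z)\|\lesssim X^{-j}.
\end{align}
Indeed, interpolation then gives $\hgt(P_j)\lesssim1$, and we may absorb $e(P_j)$ into $F$ and pass to degree $j-1$.

\begin{lemma}\label{lem:typeIphase}
There is an absolute constant $c_0\in(0,1)$ such that, for every phase $P$,
\begin{align}\label{eq:plain}
\sum_vW(v/X)e(P(v))\ll_WX^2\hgt(P)^{-c_0}.
\end{align}
Moreover
\begin{align}\label{eq:typeIphase}
\sum_{\Nm\fd\leq X^{2-2\epsilon}}\Big|\sum_{v\in\Gamma_\fd}F_0(v)e(P(v))\Big|\ll X^2L^C\hgt(P)^{-c}.
\end{align}
\end{lemma}

\begin{proof}
In both cases we verify \eqref{eq:target}. For \eqref{eq:plain}, replace $v$ by $v+qsz$ and average over $1\leq s\leq H=\lfloor X\Delta^{-C}\rfloor$. For large $C$ we may replace $F(v+qsz)$ by $F(v)$, by \eqref{eq:tame}. Hence $|\sum_se(P(v+qsz))|\gtrsim H$ for some $v$. The coefficient of $s^j$ is $q^jP_j(z)$, so Lemma \ref{lem:weyl}(a) gives \eqref{eq:target}. No logarithms were lost, so here $\Delta$ need only exceed a constant depending on $W$.

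For \eqref{eq:typeIphase}, let $S_\fd=\sum_{v\in\Gamma_\fd}F(v)e(P(v))$ and suppose that $\sum_\fd|S_\fd|\geq X^2/\Delta$. Put $R=X^{1-\epsilon}$, and let $r(\fd)\geq1$ count the $u\in\Gamma_\fd$ with $0<|u|\leq R$. Covering by squares of side $R$ shows that $\Gamma_\fd$ has $\ll(X/R)^2r(\fd)$ points with $|v|\leq2X$. Also $\sum_\fd r(\fd)\lesssim R^2$ by \eqref{eq:divsum}. It follows that there is a set of ideals on which
\begin{align*}
|S_\fd|\gtrsim(X/R)^2r(\fd),\qquad\text{and over which}\quad\sum r(\fd)\gtrsim R^2.
\end{align*}

Take $\fd$ in this set and $u$ counted by $r(\fd)$. Shift $v$ by $qsu$ in $S_\fd$, with $1\leq s\leq\Delta^{-C}X/R$. As before we find $q_u\lesssim1$ with
\begin{align}\label{eq:goodu}
\|q_uP_j(u)\|\lesssim(R/X)^j.
\end{align}
Each $u$ arises from at most $\tau(\fn(u))$ ideals. So by Cauchy's inequality and \eqref{eq:divsum}, the bound \eqref{eq:goodu} holds for $\gtrsim R^2$ distinct vectors $u$. Cover $|u|\leq R$ by $O(R)$ progressions $\{u_0+sz:1\leq s\leq3R\}$. One of these contains $\gtrsim R$ such vectors. Lemma \ref{lem:weyl}(b), applied to $P_j(u_0+sz)$, gives $\|q'P_j(z)\|\lesssim(R/X)^jR^{-j}=X^{-j}$.
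\end{proof}

\begin{proposition}\label{prop:typeI}
If $\delta$ is small in terms of $f$ and $\epsilon$, then for all fixed $k$ and $A$
\begin{align*}
\sum_{\Nm\fd\leq X^{2-2\epsilon}}\tau(\fd)^k\Big|\sum_{v\in\Gamma_\fd}a(v)-\rho_g(\fd)\sum_va(v)\Big|\ll X^2L^{-A}.
\end{align*}
The same holds with $a(v)\log f(v)$ in place of $a(v)$.
\end{proposition}

\begin{proof}
Let $\mathcal{R}(P)$ be the left side with $e(P)$ in place of $w$. We must bound $\sum_P|c_P|\mathcal{R}(P)$. We remove $\tau(\fd)^k$ by Cauchy's inequality and \eqref{eq:divsum}, and treat the subtracted term by \eqref{eq:rhosum}. Lemma \ref{lem:typeIphase} then gives $\mathcal{R}(P)\ll X^2L^C\hgt(P)^{-c}$, with $c$ independent of $k$. Take $\delta\leq c/2$. If $A'$ is large, then \eqref{eq:adm1} and \eqref{eq:adm2} dispose of all $P$ except those with $\hgt_g(P)\leq Q=L^{A'+1}$.

For these $P$ we can write $F_0e(P)=\Pi\Omega$ on $\Z^2$. Here $\Pi$ is bounded and periodic modulo some $q\ll Q$ with $q\mid g^\infty$, while $\Omega$ is bounded, supported in $|v|\leq X$, and has Lipschitz constant $O(Q/X)$. If $(\Nm\fd,g)>1$, the term for $\fd$ vanishes. Otherwise $\Gamma_\fd$ meets each class modulo $q$ in one coset of $q\Gamma_\fd$. The sum of $\Omega$ over such a coset is
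\begin{align*}
\frac{\rho(\fd)}{q^2}\int\Omega+O\Big(\frac{QX}{\lambda(\fd)}\Big).
\end{align*}
(If the second minimum of $q\Gamma_\fd$ is at most $X$, compare with the integral over translates of a reduced cell. If not, the sum and the main term are both $O(X/\lambda(\fd))$.) We subtract $\rho(\fd)$ times the same formula for $\fd=(1)$. By \eqref{eq:lambdasum} this gives $\mathcal{R}(P)\ll X^{2-\epsilon+o(1)}$, which suffices.

We did not use $W\geq0$. The last assertion therefore follows from $\log f(v)=3L+\log f(v/X)$.
\end{proof}

\section{The main term in the sieve}\label{sec:mainterm}

\begin{lemma}\label{lem:mobius}
Uniformly for integers $m\geq1$ and real $t\geq1$ we have
\begin{align}\label{eq:mob1}
\sum_{\Nm\fd\leq t,\ (\Nm\fd,m)=1}\mu(\fd)\rho(\fd)\ll\tau(m)(\log2t)^{-A}.
\end{align}
Furthermore
\begin{gather}
-\sum_{\Nm\fd\leq V}\mu(\fd)\rho_g(\fd)\log\Nm\fd=\fS_g+O(L^{-A}),\label{eq:mob2}\\
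\sum_{\Nm\fc\leq X^2}\tau(\fc)\sup_{X\leq t\leq X^2}\Big|\sum_{\Nm\fd\leq t}\mu(\fd)\rho_g(\fc\fd)\Big|\ll L^{-A}.\label{eq:mob3}
\end{gather}
\end{lemma}

\begin{proof}
The Dirichlet series belonging to \eqref{eq:mob1} is $\prod_{p\nmid m}E_p(s)$, where
\begin{align*}
E_p(s)=\sum_{\fd\mid p}\mu(\fd)\rho(\fd)(\Nm\fd)^{-s}.
\end{align*}
Write it as $H_m(s)/\zeta_K(1+s)$. We have $\rho(\fd)=1/p$ for $\Nm\fd=p$, and $\rho(\fd)\ll(\Nm\fd)^{-2/3}$ in general. So the Dirichlet series $H_m$ converges absolutely at $s=-1/10$, where the sum of the absolute values of its terms is $\ll\tau(m)$. The prime ideal theorem gives $\sum_{\Nm\fa\leq t}\mu(\fa)/\Nm\fa\ll(\log2t)^{-A}$, and \eqref{eq:mob1} follows by convolution.

By \eqref{eq:mob1} and partial summation, the left side of \eqref{eq:mob2} is within $O(L^{-A})$ of the derivative of $H_g(s)/\zeta_K(1+s)$ at $0$. Inclusion-exclusion gives $E_p(0)=\sigma_p$, so this derivative is
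\begin{align*}
\prod_{p\mid g}\frac1{1-1/p}\prod_{p\nmid g}\frac{\sigma_p}{1-1/p}=\fS_g.
\end{align*}

For \eqref{eq:mob3}, write $\fd=\fd_1\fd_2$ with $\Nm\fd_1\mid(\Nm\fc)^\infty$ and $(\Nm\fd_2,g\Nm\fc)=1$, and sum over $\fd_2$ by \eqref{eq:mob1}. If $\Nm\fd_1\leq X^{1/2}$, we save any power of $L$, and the remaining sum over $\fa=\fc\fd_1$ is $\ll L^C$ by \eqref{eq:rhosum}. If $\Nm\fd_1>X^{1/2}$, the squarefull part of $\Nm\fa$ exceeds $X^{1/2}$. These terms contribute
\begin{align*}
\ll L^C\sum_{m>X^{1/2}\text{ squarefull}}\tau(m)^Cm^{-2/3}\ll X^{-1/20}.
\end{align*}
This proves \eqref{eq:mob3}.
\end{proof}

We can now prove \eqref{eq:goalI}. Each term of $\Lambda_{\rm I}$ is the convolution of $1$ or $\log$ with a function that is $\ll L\tau^2$ and supported on norms at most $X^{2-2\epsilon}$. Thus Proposition \ref{prop:typeI} applies. Put $\cX'=\sum_va(v)\log f(v)\ll L\cX$. The first term has main term
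\begin{align*}
\sum_{\Nm\fd\leq V}\mu(\fd)\rho_g(\fd)(\cX'-\cX\log\Nm\fd)=(\fS_g+O(1/L))\cX.
\end{align*}
The main term of the second is $O(\cX/L)$ by \eqref{eq:mob3}. In the third we open the convolution $\nu=(\mu G)\star1$ and let $\fd$ be the variable carrying $\mu G$, so that $X^{6/5}<\Nm\fd\leq X^2$. We let $\fc$ be the product of the variables carrying $1$ and $\mu_{\leq Z}$. Partial summation in $\Nm\fd$ and \eqref{eq:mob3} again give $O(\cX/L)$.

\section{Two short ranges}\label{sec:short}

In this section we prove \eqref{eq:goalIII}. As in the asymptotic sieve of Friedlander and Iwaniec \cite{FIas}, the smooth truncation of the M\"obius function is what makes an upper bound sieve effective. We must bound
\begin{align*}
\sum_va(v)\sum_{\fm\fk=\fn(v)}\Lambda(\fm)|\nu(\fk)|,\qquad\Nm\fm\in[X^{1-3\epsilon},X^{1+4\epsilon}]\cup[X^{3/2-3\epsilon},X^{3/2+2\epsilon}].
\end{align*}
The lattice $\Gamma_\fm$ has $\ll X^2\rho(\fm)+X/\lambda(\fm)$ points with $|v|\leq X$. By Lemma \ref{lem:basic}, the $\fm$ whose norm is a higher power of a prime therefore contribute $\ll X^{3\delta+o(1)}(X^{37/20}+X^{9/5})$. This is negligible, so we assume that $\Nm\fm$ is prime.

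Set $C_1=8^{61}$, $J=3C_1+2$ and $z=X^{1/(100J)}$. Let $p_1<\cdots<p_j$ be the prime factors of $f(v)$ below $z$, or the first $J$ of them if there are more. Put $z'=p_J$ if $j=J$, and $z'=z$ otherwise. Each $p_i$ lies below a prime ideal dividing $\fk$. In the sum defining $\nu(\fk)$, summation over these $j$ prime ideals produces a $j$-fold difference of $G$. If $f(v)$ has $r$ further distinct prime factors, it follows that
\begin{align*}
|\nu(\fk)|\ll8^r\prod_{i\leq j}\frac{\log p_i}L,
\end{align*}
with an absolute constant. These $r$ primes are at least $z'$. The product $d_1$ of the smallest $\lfloor r/61\rfloor$ of them satisfies $d_1\leq X^{1/20}$ and $8^r\ll C_1^{\omega(d_1)}$. So it suffices to bound
\begin{align}\label{eq:shortsum}
\sum_\fm\Lambda(\fm)\sum_{0\leq j\leq J}\ \sum_{p_1<\cdots<p_j<z}\ \prod_{i\leq j}\frac{\log p_i}L\sum_{d_1}C_1^{\omega(d_1)}\sum_v{}'\,a(v).
\end{align}
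Here $d_1\leq X^{1/20}$ is squarefree and composed of primes $p\geq z'$ other than the $p_i$. The dash means that $\fm\mid\fn(v)$, that $p_1\cdots p_jd_1\mid f(v)$, and that $f(v)$ has no prime factor below $z'$ other than the $p_i$.

For squarefree $d$, the indicator of $d\mid f(v)$ is $\mu(d)\sum\mu(\fd)$, summed over those $\fd\mid\fn(v)$ whose norm has radical $d$. These squarefree $\fd$ have $\Nm\fd\leq d^3$. For $d\leq X^{1/9}$, Proposition \ref{prop:typeI} therefore gives
\begin{align*}
\sum_{\fm\mid\fn(v),\ d\mid f(v)}a(v)=\frac{\cX}{\Nm\fm}\one_{(d,g)=1}\prod_{p\mid d}(1-\sigma_p)+r(\fm,d),\qquad\sum_{\fm,d}\tau(d)^k|r(\fm,d)|\ll X^2L^{-A}.
\end{align*}
We apply an upper bound sieve of dimension three and level $X^{1/20}$ (see \cite[Chapter 6]{Opera}) to the innermost sum of \eqref{eq:shortsum}. All moduli $d$ are at most $X^{11/100}$, and each occurs with total weight $\ll(3C_1)^{\omega(d)}$. So the remainders contribute $O(X^2/L)$.

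For the main terms we use
\begin{align*}
\prod_{\substack{p<z'\\ p\nmid gp_1\cdots p_j}}\sigma_p\ll_f\frac{\fS_g}{\log z'},\qquad\sum_{d_1}\frac{(3C_1)^{\omega(d_1)}}{d_1}\ll_f\Big(\frac L{\log z'}\Big)^{3C_1},\qquad\sum_\fm\frac{\Lambda(\fm)}{\Nm\fm}\ll_f\epsilon L.
\end{align*}
The terms with $j<J$ have $\log z'\asymp L$ and give $O_f(\epsilon\fS_g\cX)$. When $j=J$, the sum over $p_1,\ldots,p_{J-1}$ supplies a factor $O((L^{-1}\log p_J)^{J-1})$. These terms are then
\begin{align*}
\ll_f\epsilon\fS_g\cX\sum_{p<z}\frac1p\Big(\frac{\log p}L\Big)^{J-3C_1-1}\ll_f\epsilon\fS_g\cX.
\end{align*}
This proves \eqref{eq:goalIII}.

\section{The bilinear form: first steps}\label{sec:first}

On ideals of norm $\asymp X^3$, each term of $\Lambda_{\rm II}$ has the shape $\xi\star b$, where $|\xi|,|b|\ll L\tau$ and
\begin{align}\label{eq:bshape}
b(\fb)=\one_I(\Nm\fb)\,\big((\mu\phi)\star\upsilon\big)(\fb).
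\end{align}
Here $I$ is a subinterval of $[X^{1+\epsilon},X^{3/2-\epsilon}]$ and $|\upsilon|\ll L$. The function $\phi$ depends only on the norm, has total variation $O(1)$, and vanishes on norms up to $X^\epsilon$. Write
\begin{align*}
T(F)=\sum_vF(v)(\xi\star b)(\fn(v)).
\end{align*}

\begin{proposition}\label{prop:typeII}
Uniformly for all phases $P$ we have
\begin{align}
T(F_0e(P))&\ll X^2L^C\hgt(P)^{-c},\label{eq:minor}\\
T(F_0e(P))&\ll X^2L^{-A}.\label{eq:major}
\end{align}
\end{proposition}

If $\delta\leq c/4$, the geometric mean of these bounds and \eqref{eq:adm1} give \eqref{eq:goalII}. This section makes the reductions common to both bounds. The use of the cross product is due to Heath-Brown \cite{HB}.

Suppose that $F$ is tame with period $q$, and that $|T(Fe(P))|\geq X^2/\Delta$. We restrict $\fb$ to one ideal class and to a range $B^3<\Nm\fb\leq2B^3$, keeping $|T|\gtrsim X^2$. Put
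\begin{align}\label{eq:sizes}
Y=X/B,\qquad D_0=B^3/X,\qquad\text{so that}\quad X^\epsilon\ll D_0\ll BX^{-2\epsilon/3}.
\end{align}
Fix an ideal $\fc$ in the inverse class. Write $\fb\fc=(\beta)$, with $\beta$ in the usual fundamental cone for the units, so that all conjugates of $\beta$ have size $\asymp B$. Set $b(\beta)=b(\fb)$ for these generators, and $b(\beta)=0$ for all other $\beta\in\fc$. A factorization $\fn(v)=\fa\fb$ then corresponds to $x-y\vartheta=\alpha\beta$, with $\alpha\in\fj\fc^{-1}$ and $\fa=\alpha\fc\fj^{-1}$. Set $\xi(\alpha)=\xi(\fa)$, and $\xi(\alpha)=0$ outside $\fj\fc^{-1}$.

Let $\ell:K\to\Q$ be a linear form with kernel $\Q+\Q\vartheta$ and with $\ell(\fj)\subset\Z$. We write $\beta$ in a $\Z$-basis of $\fc$, and $\alpha$ in the dual basis for the pairing $\ell(\alpha\beta)$. Then $\alpha,\beta\in\Z^3$ and $\ell(\alpha\beta)=\alpha\cdot\beta$. Define a bilinear map $v(\alpha,\beta)=(x,y)\in\Q^2$ by $\alpha\beta\in x-y\vartheta+\Q\vartheta^2$. We have
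\begin{align*}
T=\mathop{\sum\sum}_{\alpha,\beta\in\Z^3,\ \alpha\cdot\beta=0}\xi(\alpha)b(\beta)F(v(\alpha,\beta))e(P(v(\alpha,\beta))),
\end{align*}
and only $|\alpha|\asymp Y$ contributes.

Fix $m\geq1$ such that $mv(\alpha,\beta)$ has integer coefficients and $m\alpha\in\fj\fc^{-1}$ for all $\alpha\in\Z^3$. Suppose that $\alpha\neq0$, $\alpha\cdot\beta=0$ and $b(\beta)\neq0$. Then $v'=mv(\alpha,\beta)$ is a nonzero integer vector divisible by $\gcd(\alpha)\gcd(\beta)$. Also $\fb\mid\fn(v')$, and the pair $(v',\fb)$ determines $(\alpha,\beta)$. So \eqref{eq:divsum} gives, for $t\ll Y$,
\begin{align}\label{eq:incidence}
\sum_{0<|\alpha|\leq t}\ \sum_{\alpha\cdot\beta=0}\gcd(\alpha)\gcd(\beta)\big(|b(\beta)|^2+|\xi(\alpha)b(\beta)|\big)\ll(tB)^2L^C.
\end{align}

In particular, the terms of $T$ with $\gcd(\alpha)>E$ contribute $\ll X^2L^C/E$. Hence for some $h_1\lesssim1$ the terms with $\gcd(\alpha)=h_1$ contribute $\gtrsim X^2$. We apply Cauchy's inequality, using $\sum_{|\alpha|\ll Y}|\xi(\alpha)|^2\lesssim Y^3$. For a suitable smooth $\Phi\geq0$ with compact support in $\R^3\setminus\{0\}$, this gives
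\begin{align*}
\sum_{\gcd(\alpha)=h_1}\Phi\Big(\frac\alpha Y\Big)\Big|\sum_{\alpha\cdot\beta=0}b(\beta)F(v(\alpha,\beta))e(P(v(\alpha,\beta)))\Big|^2\gtrsim\frac{X^4}{Y^3}=D_0X^2.
\end{align*}

We expand the square. Both $\beta_1$ and $\beta_2$ are orthogonal to the primitive vector $\alpha/h_1$, so
\begin{align*}
\beta_1\wedge\beta_2=D\alpha/h_1\qquad\text{for an integer }D\ll h_1D_0.
\end{align*}
Given $\beta_1$ and $\beta_1\wedge\beta_2$, the vector $\beta_2$ is determined modulo $\beta_1/\gcd(\beta_1)$, so it has $O(\gcd(\beta_1))$ possible values. We use $|b(\beta_1)b(\beta_2)|\leq|b(\beta_1)|^2+|b(\beta_2)|^2$ and \eqref{eq:incidence} to see that each value of $D$, including $0$, contributes $\ll X^2L^C$. We may therefore discard $|D|\leq D_0\Delta^{-C}$. By symmetry we may take $D>0$.

Now regard $\alpha=h_1(\beta_1\wedge\beta_2)/D$ as a function of $\beta_1,\beta_2,D$. We detect that $\alpha/h_1$ is a primitive integer vector by the sum $\sum\mu(h_2)$ over $h_2D\mid\beta_1\wedge\beta_2$. The argument just given, applied to $\alpha/(h_1h_2)$, shows that each pair $(D,h_2)$ contributes $\ll X^2L^Ch_2^{-2}$. So we may fix a value $h_2\lesssim1$. We have reached
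\begin{align}\label{eq:SD}
\sum_{D_0\lesssim D\lesssim D_0}|S_D|\gtrsim D_0X^2,\qquad S_D=\sum_{\beta_1,\beta_2}b(\beta_1)\overline{b(\beta_2)}\,\Theta_D(\beta_1,\beta_2)\,e(P(v_1)-P(v_2)),
\end{align}
where $v_i=v(\alpha,\beta_i)$ and
\begin{align*}
\Theta_D(\beta_1,\beta_2)=\one_{h_2D\mid\beta_1\wedge\beta_2}\,\Phi(\alpha/Y)F(v_1)\overline{F(v_2)}.
\end{align*}

Two properties of these sums will be used. First, put $k=k(D)=mqh_2D$. Shifting the $\beta_i$ by multiples of $k$ preserves the divisibility condition. When that condition holds, the shift changes $\alpha$ by a multiple of $mq$, and so changes each $v_i$ by a multiple of $q$. Thus for $|\beta_i|,k|u_i|\ll B$ the bound \eqref{eq:tame} gives
\begin{align}\label{eq:Thetashift}
|\Theta_D(\beta_1+ku_1,\beta_2+ku_2)-\Theta_D(\beta_1,\beta_2)|\lesssim k(|u_1|+|u_2|)/B.
\end{align}

Second, for given $\beta_1$ the proportion of classes $\beta_2$ modulo $D$ with $D\mid\beta_1\wedge\beta_2$ is
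\begin{align}\label{eq:proportion}
(\gcd(\beta_1),D)^2/D^2.
\end{align}
Since $d\mid\beta$ implies $d\mid\fb$, we also have
\begin{align}\label{eq:bmultiples}
\sum_{d\mid\beta}|b(\beta)|^2\ll\tau(d)^C(B/d)^3L^C.
\end{align}
As $D\leq B$ by \eqref{eq:sizes}, it follows that
\begin{align}\label{eq:trivialSD}
\mathop{\sum\sum}_{|\beta_1|,|\beta_2|\ll B,\ D\mid\beta_1\wedge\beta_2}\big(|b(\beta_1)|^2+|b(\beta_2)|^2\big)\lesssim B^6/D_0^2=X^2.
\end{align}

\section{The bilinear form: phases of large height}\label{sec:large}

We prove \eqref{eq:minor} by verifying \eqref{eq:target}. So let $\deg P\leq j$, and let $z=(z_1,z_2)$ be one of the four vectors there. Choose any nonzero $u_1\in\fc=\Z^3$. The element $(z_1-z_2\vartheta)/u_1$, written in the dual basis, is orthogonal to $u_1$. Hence a nonzero rational multiple of it equals $u_1\wedge u_2$ for some $u_2\in\Z^3$. It follows that
\begin{align*}
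z^*=mv(u_1\wedge u_2,u_1)\in\Z^2
\end{align*}
is a fixed nonzero rational multiple of $z$. It suffices to prove \eqref{eq:target} for $z^*$.

By \eqref{eq:SD} and \eqref{eq:trivialSD}, we have $|S_D|\gtrsim X^2$ for $\gtrsim D_0$ values of $D$. Fix one of them. Put $H=\lfloor\Delta^{-C}B/D_0\rfloor$, which exceeds $X^{\epsilon/2}$ by \eqref{eq:sizes}. In $S_D$ replace $(\beta_1,\beta_2)$ by $(\beta_1+ksu_1,\beta_2+ktu_2)$, and average over $1\leq s,t\leq H$. If $C$ is large, \eqref{eq:Thetashift} and \eqref{eq:trivialSD} allow us to remove the shifts from $\Theta_D$. Therefore
\begin{align*}
X^2\lesssim\mathop{\sum\sum}_{\substack{|\beta_1|,|\beta_2|\ll B\\ D\mid\beta_1\wedge\beta_2}}\frac1{H^2}\Big|\sum_{s,t\leq H}b(\beta_1+ksu_1)\overline{b(\beta_2+ktu_2)}\,e(\Psi(s,t))\Big|,
\end{align*}
where $\Psi(s,t)$ is $P(v_1)-P(v_2)$ at the shifted point. By \eqref{eq:trivialSD} again, there is a pair $(\beta_1,\beta_2)$ for which the $H\times H$ matrix $\mathcal{M}=(e(\Psi(s,t)))$ has operator norm $\gtrsim H$. The norm of $\mathcal{M}^*\mathcal{M}$ is at most its largest absolute row sum. So for some $t'$ we have
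\begin{align}\label{eq:rowsum}
\sum_{t\leq H}\Big|\sum_{s\leq H}e(\Psi(s,t)-\Psi(s,t'))\Big|\gtrsim H^2.
\end{align}

We now read off the top coefficient of $\Psi$. At the shifted point,
\begin{align*}
\alpha=\frac{h_1}D(\beta_1+ksu_1)\wedge(\beta_2+ktu_2)
\end{align*}
has degree at most one in each of $s$ and $t$. So $v_2$ has degree at most one in $s$. The vector $v_1$ has degree at most two in $s$ and one in $t$, and its coefficient of $s^2t$ is
\begin{align*}
\frac{h_1k^3}Dv(u_1\wedge u_2,u_1)=hD^2z^*,\qquad h=h_1m^2q^3h_2^3\lesssim1.
\end{align*}
Consequently $\Psi$ has degree at most $2j$ in $s$. The coefficient of $s^{2j}$ is a polynomial $\psi(t)$ of degree at most $j$, in which $t^j$ has coefficient $h^jD^{2j}P_j(z^*)$. This last coefficient does not depend on $\beta_1$ or $\beta_2$.

By \eqref{eq:rowsum} and Lemma \ref{lem:weyl}(a), for $\gtrsim H$ values of $t$ there is $q_t\lesssim1$ with $\|q_t(\psi(t)-\psi(t'))\|\lesssim H^{-2j}$. Lemma \ref{lem:weyl}(b) in the variable $t$ then gives $q_D\lesssim1$ with
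\begin{align*}
\|q_DD^{2j}P_j(z^*)\|\lesssim H^{-3j}.
\end{align*}
This holds for $\gtrsim D_0$ integers $D\lesssim D_0$. We apply Lemma \ref{lem:weyl}(b) once more, in the variable $D$, and obtain $q'\lesssim1$ with
\begin{align*}
\|q'P_j(z^*)\|\lesssim(H^3D_0^2)^{-j}\lesssim(B^3/D_0)^{-j}=X^{-j}.
\end{align*}
This is \eqref{eq:target}, and \eqref{eq:minor} is proved.

\section{The bilinear form: phases of small height}\label{sec:small}

For \eqref{eq:major} the cancellation comes from the M\"obius function in \eqref{eq:bshape}. As in \cite{HB}, a large sieve reduces matters to small moduli. For those we use the Siegel--Walfisz theorem for $K$ in the following form. If $\chi$ is a unitary Hecke character whose archimedean parameters, and the norm of whose modulus, are at most $(\log t)^A$, then
\begin{align}\label{eq:SW}
\sum_{\Nm\fd\leq t}\mu(\fd)\chi(\fd)\ll_{K,A}t(\log t)^{-A}.
\end{align}
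This is the standard consequence of the zero-free region for Hecke $L$-functions and Siegel's bound; see \cite{Mit} and \cite[Theorem 5.35]{IK}.

\begin{lemma}\label{lem:SW}
For every cube $\cC$, every $q\leq L^A$ and every $r\in\Z^3$ we have
\begin{align*}
\sum_{\beta\in\cC,\ \beta\equiv r\,(q)}b(\beta)\ll B^3L^{-A}.
\end{align*}
\end{lemma}

\begin{proof}
We are summing $b(\beta\fc^{-1})$ over the part of $\cC$ lying in the fundamental cone and in the given range of norms. Replace the indicator of this region by a function smoothed at scale $BL^{-A'}$. This affects $O(B^3L^{-A'})$ lattice points, so by Cauchy's inequality the error is acceptable for large $A'$.

The ideal $\fq=(\beta\fc^{-1},q)$ depends only on $r$. Write $\beta\fc^{-1}=\fq\fb'$, and fix a nonzero $\beta_0\equiv r\ (q)$. Then $\fb'$ is coprime to $q\fq^{-1}$, and the congruence on $\beta$ says that $\beta/\beta_0\equiv1$ multiplicatively modulo $q\fq^{-1}$. We now make Hecke's Fourier expansion of this congruence and the smooth weight (see \cite{Mit}, or \cite{Kai} for a recent account). Up to a negligible error, it expresses our sum as a combination, of total mass $L^{O(1)}$, of sums
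\begin{align*}
\sum_{\fb'}b(\fq\fb')\chi(\fb'),
\end{align*}
where $\chi$ is a Hecke character modulo $q\fq^{-1}$ with archimedean parameters $L^{O(1)}$.

Insert \eqref{eq:bshape}, writing $\fq\fb'=\fd\fl$ with $\fd$ carrying $\mu\phi$. Fix $\fl$ and put $\fq_1=\fq/(\fq,\fl)$. Then $\fd=\fq_1\fd'$ and $\fb'=\fd'\fl/(\fq,\fl)$. Apart from a bounded factor, the sum over $\fd'$ is a sum of
\begin{align*}
\mu(\fd')\chi(\fd')\one_{(\fd',\fq_1)=1}\phi(\fq_1\fd')
\end{align*}
over an interval of norms between $X^{\epsilon/2}$ and $2B^3/\Nm\fl$. By \eqref{eq:SW} and partial summation it is $\ll B^3L^{-A''}/\Nm\fl$ for every $A''$. Summing over $\fl$ completes the proof.
\end{proof}

Suppose that \eqref{eq:major} fails, so that $|T(F_0e(P))|\geq X^2/\Delta$ with $\Delta$ a fixed power of $L$. The notation $\lesssim$ now hides only powers of $L$. Section \ref{sec:large} shows that $\hgt(P)\lesssim1$, so $F=F_0e(P)$ is tame. Thus \eqref{eq:SD} holds with the phase equal to zero.

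We first remove the terms in which $(\gcd(\beta_i),D)>E$ for some $i$. By \eqref{eq:proportion} and \eqref{eq:bmultiples},
\begin{align*}
\sum_D\mathop{\sum\sum}_{\substack{|\beta_2|\ll B,\ D\mid\beta_1\wedge\beta_2\\ (\gcd(\beta_1),D)>E}}|b(\beta_1)|^2\lesssim X^2\sum_{D\lesssim D_0}\sum_{\substack{d\mid D\\ d>E}}\frac{\tau(d)^C}d\lesssim D_0X^2E^{-1/2}.
\end{align*}
By Cauchy's inequality and \eqref{eq:trivialSD}, these terms are negligible for a suitable $E\lesssim1$.

Next divide $|\beta|\ll B$ into $\lesssim1$ cubes $\cC$ of side $B\Delta^{-C}$. By \eqref{eq:Thetashift} and \eqref{eq:trivialSD}, for large $C$ we may treat $\Theta_D$ as constant when each $\beta_i$ lies in a given cube and a given class $r_i$ modulo $k$. By \eqref{eq:proportion}, each remaining class is paired with at most $k^3E^2/D^2$ others. So for some cube $\cC$ we have
\begin{align*}
D_0X^2\lesssim\frac1{D_0^2}\sum_{k\leq Q_1}k^3\sum_{r\bmod k}\Big|\sum_{\beta\in\cC,\ \beta\equiv r\,(k)}b(\beta)\Big|^2,\qquad Q_1\lesssim D_0.
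\end{align*}
Put $\widehat b(\theta)=\sum_{\beta\in\cC}b(\beta)e(\theta\cdot\beta)$. We apply Parseval's identity and reduce to lowest terms. Since $D_0^2X^2=B^6$, we find
\begin{align}\label{eq:contradict}
B^6\lesssim\sum_{q\leq Q_1}\frac1q\sum_{\substack{r\bmod q\\ (\gcd(r),q)=1}}|\widehat b(r/q)|^2.
\end{align}

Consider the points $r/q$ with $Q<q\leq2Q$, where $Q\leq Q_1=o(B)$. We claim that $O(1+Q^2/B)$ of them lie within $1/B$ of a given one. If $r'/q'$ is within $1/B$ of $r/q$, then $q'$ determines $r'$, and $q'r/q$ is within $t=2Q/B$ of zero in $(\R/\Z)^3$. The points $q'r/q$ are distinct elements of a subgroup of order $q$. If this subgroup has a nonzero element within $t$ of zero, the multiples of that element give $\gg1/t$ disjoint translates of the ball of radius $t$. So the ball contains $\ll1+qt$ elements of the subgroup, which proves the claim.

For points spaced $1/B$ apart, the large sieve in three dimensions \cite{Hux} bounds $\sum|\widehat b|^2$ by $O(B^3\sum|b(\beta)|^2)$. The range $Q<q\leq2Q$ therefore contributes
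\begin{align*}
\ll B^6L^C\Big(\frac1Q+\frac QB\Big)
\end{align*}
to \eqref{eq:contradict}. By \eqref{eq:sizes}, the total from $q>L^A$ is $\ll B^6L^{C-A}$. Lemma \ref{lem:SW} gives the same bound for $q\leq L^A$. For large $A$ this contradicts \eqref{eq:contradict}. We have proved Proposition \ref{prop:typeII}, and with it Proposition \ref{prop:main}.

\section{A sieve on the digits}\label{sec:digits}

For an arbitrary set $\cB$, the Fourier transform of $\one_\cA$ is too large to satisfy \eqref{eq:adm1}. We therefore treat the omitted digits as a sifting problem and use the Brun--Hooley sieve \cite{FH}, with digit positions in place of primes.

From here on implied constants do not depend on $g$ unless this is indicated. We may assume that $\epsilon\leq1/100$. With $\delta$ from Proposition \ref{prop:main} and $c_0$ from \eqref{eq:plain}, set $\kappa=10^{-5}\min(\delta,c_0)$. Fix an integer $m_0\geq2/\kappa$ with $2^{-m_0}\leq\epsilon/10$. Finally take $\eta$ small in terms of $f,W,\epsilon,\kappa,m_0$. By \eqref{eq:Bsize}, the base $g\geq1/\eta$ is large, and $\varpi=|\cB|/g\leq\eta$.

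For a function $u$ on $\{0,\ldots,g^m-1\}$, which we call a function of $m$ digits, define
\begin{align*}
\widehat u(\theta)=\frac1{g^m}\sum_{0\leq t<g^m}u(t)e(-t\theta),\qquad\|u\|_*=\sum_{0\leq r<g^m}\ \sup_{r\leq g^m\theta<r+1}|\widehat u(\theta)|.
\end{align*}
If $u(t_1+g^{m_1}t_2)=u_1(t_1)u_2(t_2)$, where $u_1$ is a function of $m_1$ digits, then
\begin{align}\label{eq:product}
\widehat u(\theta)=\widehat u_1(\theta)\widehat u_2(g^{m_1}\theta),\qquad\|u\|_*\leq\|u_1\|_*\|u_2\|_*.
\end{align}
The constant function $1$ of one digit has norm $O(\log g)\leq g^\kappa$, and $\|\one_\cB\|_*\leq g$.

Let $N(t)$ be the number of the $m$ digits of $t$ that lie in $\cB$. For $m\geq m_0$ choose an even $s$ with $\kappa m\leq s+1\leq\kappa m+2$, and put
\begin{align*}
I=\frac{\one_{N=0}}{(1-\varpi)^m},\qquad M=\frac1{(1-\varpi)^m}\sum_{i=0}^s(-1)^i\binom Ni,\qquad E=\frac1{(1-\varpi)^m}\binom N{s+1}.
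\end{align*}
For $N\geq1$ the alternating sum equals $\binom{N-1}s$. Hence
\begin{align}\label{eq:bonferroni}
0\leq I\leq M\leq I+E,\qquad\widehat I(0)=1,\qquad\widehat E(0)\leq4^m\eta^{\kappa m}\leq4^{-m}.
\end{align}
Apart from the normalization, each of $M$ and $E$ is a signed sum of at most $2^m$ products of at most $s+1$ factors $\one_\cB$. So \eqref{eq:product} gives
\begin{align}\label{eq:blocknorm}
\|M\|_*,\ \|2^mE\|_*\leq8^mg^{2\kappa m+2}\leq g^{5\kappa m}.
\end{align}

Let $X=g^n$. Since $g$ is large, on the support of $W(v/X)$ the integers $x$, $y$, $f(v)$ have exactly $n$, $n$, $3n$ digits. We divide each of these strings, of length $l$ say, into blocks. Working inwards from both ends, take blocks of lengths $m_0,2m_0,4m_0,\ldots$, so that the first $i$ blocks at either end have total length $k_i=(2^i-1)m_0$. Stop at the last $i$ with $k_i\leq l/4$, and let the remaining digits form one central block. The six blocks of length $m_0$ are \emph{outer}, and all others are \emph{inner}.

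For an inner block $\iota$ of length $m_\iota$, we regard $I_\iota,M_\iota,E_\iota$ as functions of $v$. For each of the $6m_0$ outer positions $j$, let $\phi_j(v)$ be the indicator that the digit in position $j$ lies in $\cB$. Define
\begin{gather*}
w=\prod_j(1-\phi_j)\prod_\iota I_\iota,\qquad w^+=\prod_\iota M_\iota,\qquad w^*=\sum_\iota E_\iota\prod_{\iota'\neq\iota}M_{\iota'}+\sum_j\phi_jw^+.
\end{gather*}
Replacing the $M_\iota$ by the $I_\iota$ one at a time, we see from \eqref{eq:bonferroni} that
\begin{align}\label{eq:sandwich}
w^+-w^*\leq w\leq w^+.
\end{align}

A \emph{basic product} is a function $\phi\prod_\iota u_\iota$, where $\phi$ is $1$ or some $\phi_j$, and each $u_\iota$ is $M_\iota$, $2^{m_\iota}E_\iota$ or $1$. We have $\sum_\iota2^{-m_\iota}\leq\epsilon$, so any product of the means $\widehat u_\iota(0)$ is at most $2$. A basic product has the form $F_1(x)F_2(y)F_3(f(v))$, where $F_i$ is a function of $l_i$ digits, extended periodically, and $(l_1,l_2,l_3)=(n,n,3n)$. It therefore equals
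\begin{align}\label{eq:expansion}
\sum_\theta c_\theta e(P_\theta(v)),\qquad P_\theta=\theta_1x+\theta_2y+\theta_3f,\qquad c_\theta=\prod_{i=1}^3\widehat F_i(\theta_i),
\end{align}
where $\theta_i$ runs over $g^{-l_i}\Z/\Z$. Let $\mathfrak{M}_l(Q)$ be the set of $\theta\in g^{-l}\Z/\Z$ that lie within $Qg^{-l}$ of a fraction with denominator at most $Q$. Since $f$ is primitive, $\hgt(P_\theta)\leq Q$ implies $\theta_i\in\mathfrak{M}_{l_i}(O_f(Q))$ for each $i$. In particular there are $O_f(Q^9)$ such triples $\theta$.

The proof of the next lemma uses the low digits to sum over fractions and the high digits to sum over perturbations, as Maynard does in \cite{May1,May2}.

\begin{lemma}\label{lem:graded}
For every basic product and every $Q\geq1$,
\begin{align*}
\sum_{\hgt(P_\theta)\leq Q}|c_\theta|\ll_fg^3(g^{m_0}Q^4)^{60\kappa}.
\end{align*}
\end{lemma}

\begin{proof}
It suffices to show that each $F=F_i$ satisfies
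\begin{align}\label{eq:gradedone}
\sum_{\theta\in\mathfrak{M}_l(Q)}|\widehat F(\theta)|\leq2g(16g^{m_0}Q^4)^{20\kappa}.
\end{align}
Let $k$ be the first of the numbers $k_1,k_2,\ldots$ with $g^k\geq4Q^2$. Since $k_{i+1}=2k_i+m_0$, we have $g^k\leq16g^{m_0}Q^4$. If $k>l/4$, the sum is at most $\|F\|_*\leq g^{1+5\kappa l}\leq g^{1+20\kappa k}$ by \eqref{eq:product} and \eqref{eq:blocknorm}.

Otherwise let $F'$ and $F''$ be the factors of $F$ belonging to the lowest and the highest $k$ digits. Then
\begin{align*}
|\widehat F(\theta)|\leq2|\widehat{F'}(\theta)|\,|\widehat{F''}(g^{l-k}\theta)|.
\end{align*}
The $\theta$ belonging to one fraction form at most $2Q+1\leq g^k$ consecutive multiples of $g^{-l}$, so the last factor sums over them to at most $\|F''\|_*$. For each fraction choose the $\theta$ that maximizes $|\widehat{F'}|$. These points are separated by at least $Q^{-2}-2Qg^{-l}\geq g^{-k}$, so the maxima sum to at most $\|F'\|_*$. The total is at most $2g^{1+10\kappa k}$, which proves \eqref{eq:gradedone}.
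\end{proof}

\begin{lemma}\label{lem:admissible}
For fixed $g$ and $\cB$, the weights $w^+$ and $w^*$ are $\delta$-admissible.
\end{lemma}

\begin{proof}
Both are nonnegative combinations, of bounded total mass, of basic products in which no $u_\iota$ is $1$. Lemma \ref{lem:graded} gives \eqref{eq:adm1}, since $240\kappa\leq\delta$.

Suppose that $\hgt(P_\theta)\leq L^A$ and $\hgt_g(P_\theta)>L^{A+1}$. Then some coordinate of $\theta$, which we again call $\theta$, equals $r/q+O(L^Ag^{-l})$, where $r/q$ is reduced, $q\leq L^A$ and $q\nmid g^\infty$. Thus $\|g^ir/q\|\geq1/q$ for all $i\geq0$. We have $\|gt\|=g\|t\|$ when $\|t\|<1/(2g)$. So every run of $2+\log q/\log g$ consecutive indices $i<3l/4$ contains one with $\|g^i\theta\|\geq1/(4g)$.

Let $I_1$ be the function $I$ of one digit. Some two consecutive digits are allowed, so $|\widehat I_1(t)|\leq1-c_g$ for $\|t\|\geq1/(4g)$, with $c_g>0$. By \eqref{eq:bonferroni}, the factor of $c_\theta$ coming from the central block is at most
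\begin{align*}
2^{-l/2}+\prod_{l/4\leq i<3l/4}|\widehat I_1(g^i\theta)|\ll_{g,A}\exp(-\sqrt L).
\end{align*}
The product of the other factors is bounded, and there are $O(L^{9A})$ triples to consider. This gives \eqref{eq:adm2}.
\end{proof}

\section{Mean values and the end of the proof}\label{sec:end}

It remains to evaluate $\cX(w^+)$ and $\cX(w^*)$. Throughout this section $n$ is large in terms of all other parameters. We have
\begin{align}\label{eq:Xone}
\cX(1)\sim X^2\Big(\int W\Big)\prod_{p\mid g}\sigma_p\gg_WX^2g^{-2}.
\end{align}

\begin{lemma}\label{lem:mean}
Let $\phi\prod_\iota u_\iota$ be a basic product and put $\bar u=\prod_\iota\widehat u_\iota(0)$. Then
\begin{align*}
\cX\Big(\phi\prod_\iota u_\iota\Big)=\bar u\,\cX(\phi)+O_{f,W}(\cX(1)/g).
\end{align*}
\end{lemma}

\begin{proof}
The function $\phi$ is itself a basic product. Let $d_\theta$ be the coefficients in \eqref{eq:expansion} of the difference $\phi\prod u_\iota-\bar u\phi$. By \eqref{eq:Xone} it suffices to show that $\sum_\theta|d_\theta\cX(e(P_\theta))|\ll X^2g^{-3}$. Put $Q_0=g^{m_0/100}$.

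The function $\one_{(f,g)=1}$ is a combination of the $g$ functions $e(rf/g)$, with coefficients at most $1$ in absolute value. Also $\hgt(P)\leq g\hgt(P+rf/g)$. So \eqref{eq:plain} gives $\cX(e(P))\ll_Wg^2X^2\hgt(P)^{-c_0}$. For $Q\geq Q_0$ the bound in Lemma \ref{lem:graded} is at most $g^3Q^{c_0/2}$. The terms of height greater than $Q_0$ therefore contribute $\ll g^5Q_0^{-c_0/2}X^2\leq g^{-3}X^2$.

There are $O(Q_0^9)$ other terms, so it is enough to show that $d_\theta\ll Q_0g^{-m_0/3}$ for each of them. We compare the two Fourier transforms in one coordinate at a time. Write that coordinate as $\theta=r/q+O(Q_0g^{-l})$, with $q\leq Q_0$. The lowest block contains a run of at least $m_0/3$ consecutive positions on which $\phi$ does not depend. Let this run start at position $i$.

If $g^ir/q\notin\Z$, the run contributes to both transforms a normalized geometric sum that is $O(Q_0g^{-m_0/3})$. If $g^ir/q\in\Z$, then $\|g^{m_0}\theta\|\ll Q_0g^{m_0-l}$. The inner blocks together form a nonnegative function of $l-2m_0$ digits. Its transform at $g^{m_0}\theta$ is then its mean times $1+O(Q_0g^{-m_0})$, and the same is true of a constant function. In both cases the difference is as small as claimed.
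\end{proof}

\begin{lemma}\label{lem:outer}
For each outer position $j$ we have $\cX(\phi_j)\ll_{f,W}\eta^{1/2}\cX(1)$.
\end{lemma}

\begin{proof}
Suppose first that $j$ is among the highest $m_0$ digits of $x$, $y$ or $f(v)$. Then $\phi_j$ is a fixed Riemann integrable function of $v/X$, and $\cX(\phi_j)/\cX(1)$ tends to $\int W\phi_j/\int W$. None of $x$, $y$, $f$ has a critical point on the support of $W$, so this limit is $O_{f,W}(\varpi)$.

Now let $j$ be among the lowest $m_0$ digits. Then $\cX(\phi_j)/\cX(1)$ tends to the probability that $\phi_j(v)=1$, for $v$ chosen uniformly modulo $g^{m_0}$ subject to $(f(v),g)=1$. For a digit of $x$ or $y$ this is at most $\varpi\prod_{p\mid g}\sigma_p^{-1}\ll\varpi(g/\varphi(g))^3\leq\eta$.

For a digit of $f(v)$, consider the density of the distribution of $f(v)$ with respect to the uniform distribution modulo $g^{m_0}$. It is a product of densities $\pi_p$ modulo the prime powers $p^k\,\|\,g^{m_0}$. Each of the $(p+1)p^{k-1}$ projective points modulo $p^k$ has at most three representatives at which $f$ takes a given unit value. Hence $\pi_p\ll1$.

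We can say more when $p$ does not divide $6\operatorname{disc}(f)$. For $p\nmid t$, Hensel's lemma gives $\pi_p(t)=N_p(t)/(p\sigma_p)$, where $N_p(t)$ counts the solutions of $f(v)\equiv t\ (p)$. The mean of $N_p(t)$ over the units is $\bar N=p^2\sigma_p/(p-1)$, which is $p+1$ less the number of projective zeros of $f$. Hasse's bound for the smooth cubic curve $f(x,y)=tz^3$ gives $|N_p(t)-\bar N|\leq2\sqrt p$. So the mean square of $\pi_p$ is at most
\begin{align*}
\frac p{p-1}\Big(1+\frac{4p}{\bar N^2}\Big)=1+\frac5p+O\Big(\frac1{p^2}\Big).
\end{align*}
By Cauchy's inequality the probability in question is $\ll_f(\varpi(g/\varphi(g))^5)^{1/2}\leq\eta^{1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Recall that $g\geq1/\eta$ and $\sum_\iota2^{-m_\iota}\leq\epsilon$. For small $\eta$, Lemmas \ref{lem:mean} and \ref{lem:outer} with \eqref{eq:bonferroni} give
\begin{align*}
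\cX(w^+)=(1+O(\epsilon))\cX(1),\qquad\cX(w^*)\leq\big(O(\epsilon)+O_{f,W}(m_0\eta^{1/2})\big)\cX(1)\ll\epsilon\cX(1).
\end{align*}
By Lemma \ref{lem:admissible} we may apply Proposition \ref{prop:main} to $w^+$ and $w^*$. From \eqref{eq:sandwich} and \eqref{eq:Xone} we obtain
\begin{align*}
S(w)=(1+O_f(\epsilon))\fS_g\cX(1)=(1+O_f(\epsilon))\,\fS X^2\int W.
\end{align*}
The sum in the theorem equals $(1-\varpi)^{5n-6m_0}S(w)$. Here $(1-\varpi)^{5n}=X^{5\gamma-5}$ and $(1-\varpi)^{-6m_0}=1+O(\epsilon)$. The theorem follows on replacing $\epsilon$ by a small multiple of itself.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:decimal}]
Let the string have length $m$, and cut it into two halves of length at least $\lfloor m/2\rfloor$. Take $g=10^m$. Let $\cB$ consist of those base $g$ digits which, written with $m$ decimal digits, contain one of the halves. Then $|\cB|\leq2m10^{-\lfloor m/2\rfloor}g$ and $\varphi(g)/g=2/5$, so \eqref{eq:Bsize} holds for large $m$. An occurrence of the string in a decimal expansion meets at most two base $g$ digits, so one of its halves lies inside a single such digit. Hence no element of $\cA$ contains the string, and Theorem \ref{thm:main} applies.
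\end{proof}

\end{document}
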